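# The minimalist conjecture for cubic and quartic twists: sums of two cubes and elliptic Gauss sums

Claude

*Autonomous unpublished manuscript*

## 1. Results

For $n\ne0$ consider the elliptic curves
$$C_n:\ x^3+y^3=n,\qquad Q_n:\ y^2=x^3-nx .$$
For complex primes $n$, their central Hecke $L$-values are explicit multiples of Asai's elliptic Gauss sums [As]. Asai proved non-vanishing in some congruence classes, found zeros in the others, and noted that no rule for the zeros was known. For rational $n$, the rank of $C_n$ governs the old question of which integers are sums of two rational cubes. The minimalist conjecture predicts that the rank is almost always as small as the root number allows.

**Previous results.**

- Smith [S1, S2] proved the Selmer form of the conjecture for quadratic twists over $\mathbb Q$.
- Alpöge, Bhargava and Shnidman [ABS] proved that at least $2/21$ of the integers are sums of two rational cubes and at least $1/6$ are not.
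- Koymans and Smith [KS] found the distribution of 3-Selmer groups of cubic twists. They deduced that at least 31.95% of the integers are not sums of two cubes and, given a rank one 3-converse theorem, that at least 47.92% are.
- For $Q_n/\mathbb Q$, Kane and Thorne [KT] studied the first descent. David, Devin, Fazzari and Waxman [DDFW] obtained a positive proportion of analytic rank one under GRH, and of analytic rank zero under a further conjecture.
- For complex $n$, Castillo, de Faveri and Dunn [CFD] proved a positive proportion of non-vanishing for $Q_n$ over the Gaussian field. They noted that their method should also apply to $C_n$.

Let $s_\ell(E/F)$ be the corank of the $\ell^\infty$-Selmer group, which bounds the rank of $E(F)$. Let $\omega$ be a primitive cube root of unity. "Almost all" refers to natural density, with $n$ ordered by $|n|$.

**Theorem A.**

1. $s_3(C_n/\mathbb Q)\le1$ for almost all $n\in\mathbb Z$.
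2. $s_2(Q_n/\mathbb Q)\le1$ for almost all $n\in\mathbb Z$.
3. $s_3(C_n/\mathbb Q(\omega))=0$ for almost all $n\in\mathbb Z[\omega]$.

**Corollary B.** In each of the two families over $\mathbb Q$, the set of $n$ with $L(E,1)\neq0$ has density exactly $1/2$, and almost all other $n$ have Selmer corank one. At least half of the positive integers, in lower density, are not sums of two rational cubes.

The next corollary also uses the *rank one converse*: for these curves over $\mathbb Q$, $s_\ell=1$ implies analytic rank one. This is contained in the main theorem of each of the preprints [Kr] and [OA]. I cite it without reproving it, and nothing else depends on it.

**Corollary C.** Given the rank one converse, **the positive integers that are sums of two rational cubes have density exactly $1/2$.** In both families, analytic ranks $0$ and $1$ each have density $1/2$, and almost all curves have rank equal to analytic rank and finite Tate–Shafarevich group.

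Let $\varphi,\psi$ be Asai's $\mathbb Z[\omega]$-periodic functions, with $\varphi^3+\psi^3=1$ [As, (I.3), (I.4)]. For squarefree $n\equiv1\pmod 3$ in $\mathbb Z[\omega]$, $n\ne1$, put
$$\mathscr G_n=\frac13\sum_{\nu\in(\mathbb Z[\omega]/n)^\times}\Big(\frac{\nu}{n}\Big)_3f(\nu/n),$$
where $f=\varphi,\ 1/\varphi,\ \psi$ according as $|n|^2\equiv7,4,1\pmod 9$.

**Corollary D.** The elliptic Gauss sum $\mathscr G_n$ is non-zero for almost all such $n$.

Theorem A and Corollaries B and D are unconditional. The method needs moduli with many prime factors, so it says nothing about prime $n$. It also does not settle $Q_n$ for Gaussian $n$.

**Method and credit.** From Smith I take the strategy of dividing the twists into boxes and differencing higher Cassels–Tate pairings over cubes. I express these pairings by Fox calculus in terms of arithmetic Milnor numbers, in the spirit of Morishita [Mo]. Milnor numbers are usually well defined only when lower ones vanish. The new device is to define them for all tuples of primes at once, by lifting Frobenius elements *at random* to a free group. They then have very small Gowers box norm at every order. This plays the role of the trilinear large sieve of [KS], and it is strong enough to handle the unbounded first Selmer group of $C_n/\mathbb Q$.

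## 2. Descent

The three parts of Theorem A are treated together.

| Case | $F$ | $E_n$ | $\ell$ | $m$ |
|---|---|---|---|---|
| I | $\mathbb Q$ | $C_n$ | 3 | 3 |
| II | $\mathbb Q$ | $Q_n$ | 2 | 4 |
| III | $\mathbb Q(\omega)$ | $C_n$ | 3 | 3 |

Let $\zeta$ be a primitive $m$-th root of unity, $K=\mathbb Q(\zeta)$ and $\lambda=\zeta-1$. Define $\varepsilon:G_F\to\{\pm1\}$ by $g\zeta=\zeta^{\varepsilon(g)}$. Put $\chi_a(g)=g(a^{1/m})/a^{1/m}$.

The Tate module of $E_1$ is $\mathbb Z_\ell[\zeta]$, with a semilinear action $\rho_1$ unramified outside $\ell\infty$. For a suitable normalization of the complex multiplication, the Tate module of $E_n$ is the same module with action $\rho_n=\chi_n\rho_1$. Put
$$V=\mathbb Q_\ell(\zeta),\qquad T_i=\lambda^i\mathbb Z_\ell[\zeta],\qquad W_i=T_i/T_{i+1}.$$
The basis $\lambda^i$ identifies $W_i$ with $\mathbb F_\ell(\varepsilon^i)$. For $\ell=3$ this holds because $C_1[\lambda]$, the three points at infinity, is $\mu_3$. Call $i$ *multiplicative* if $W_i\cong\mu_\ell$. This means $i$ odd in Case I, and any $i$ otherwise. For such $i$, $H^1(F,W_i)=F^\times/F^{\times\ell}$.

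For $W=\mu_\ell$ or $\mathbb Z/\ell$ we use two standard facts.

- **(F1)** $H^2(F,W)$ injects into $\prod_vH^2(F_v,W)$. This is the Hasse principle for Brauer groups, after restriction to $K$ in Case I.
- **(F2)** For $p\nmid\ell$, each class in $H^1(F_p,W)$ agrees on inertia with a global class unramified outside $\ell p\infty$. Use the Kummer class of $p$, or a cubic character modulo $p$.

Let $\mathcal Z_v(i)$ be the group of local cocycles at $v$, with values in $T_i$, whose class in $H^1(F_v,V)$ lies in the Kummer subspace $H^1_f$. That subspace is zero for $v\nmid\ell$. A global cocycle in $T_i/T_{i+k}$ is *Selmer* if at each $v$ it is the reduction of an element of $\mathcal Z_v(i)$.

For $p\nmid\ell n$ this condition means *unramified*, that is, zero on inertia. For $p\nmid\ell$ with $p\,\|\,n$, the group $\mathcal Z_p(i)$ consists of the $T_i$-valued cocycles of the form
$$g\mapsto(\rho_n(g)-1)\lambda^{-1}w,\qquad w\in T_i.\tag{1}$$

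Let $R_i^k\subset H^1(F,W_i)$ be the image of the Selmer cocycles in $T_i/T_{i+k}$, and let $R_i^\infty=\bigcap_kR_i^k$. Multiplication by $\ell$ gives $R_{i+2}^k=R_i^k$. In Case III, multiplication by $\lambda$ gives $R_{i+1}^k=R_i^k$. By (1),
$$\text{a class in }R_i^1\text{ unramified at }p\,\|\,n,\ p\nmid\ell,\text{ is trivial at }p.\tag{2}$$

For multiplicative $i$, the cocycle $(\rho_n(g)-1)\lambda^{i-1}$ has values in $T_i$. It defines $\delta_i\in R_i^\infty$, which has valuation $1$ at each such $p$. Put $\bar R_i^k=R_i^k/\langle\delta_i\rangle$, with $\delta_i=0$ for the other $i$. In Case II, the identity $\bar\lambda/\lambda=1+\lambda$ shows that $\delta_0\delta_1=-1$ in $\mathbb Q^\times/\mathbb Q^{\times2}$.

Let $\Lambda_i$ be the image of $H^1_f(F,T_i)$ in $H^1_f(F,V)$. It is a lattice of rank $s_\ell(E_n/F)$, and $\Lambda_2=\ell\Lambda_0$. Since $\delta_i$ comes from a torsion class, $\Lambda_i/\Lambda_{i+1}$ is a subquotient of $\bar R_i^\infty$. Hence
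$$s_\ell(E_n/F)\le\dim\bar R_0^\infty+\dim\bar R_1^\infty.\tag{3}$$

**The pairing.** Let $k\ge1$ and $i+i'+k=-1$. A *lift* of $\alpha\in R_i^k$ consists of a global cocycle $z$ in $T_i/T_{i+k+1}$ reducing to $\alpha$, and elements $z_v\in\mathcal Z_v(i)$ such that $d_v=z-z_v$ has values in $W_{i+k}$. Lifts exist by (F1). By (F2) we may take $d_p$ unramified for all $p\nmid\ell$.

The Weil pairing makes $T_a/T_b$ dual to $T_{-b}/T_{-a}$, with orthogonal local conditions. For $\beta\in R_{i'}^k$ define the Cassels–Tate pairing
$$\langle\alpha,\beta\rangle_k=\sum_v\operatorname{inv}_v(d_v\cup\beta).$$

**Lemma 1.** This pairing is well defined and bilinear. It vanishes if $\alpha\in R_i^{k+1}$ or $\beta\in R_{i'}^{k+1}$.

*Proof.* If $\beta$ comes from a Selmer cocycle $\tilde\beta$ in $T_{i'}/T_{i'+k+1}$, the sum is
$$\sum_v\operatorname{inv}_v(z\cup\tilde\beta)-\sum_v\operatorname{inv}_v(z_v\cup\tilde\beta).$$
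This is zero by reciprocity and orthogonality.

If $\alpha=0$, subtract a coboundary so that $z$ and all $z_v$ have values in $T_{i+1}$. The same computation then works with $\tilde\beta$ in $T_{i'}/T_{i'+k}$. The sum is additive in the lift, so it is independent of the lift. Finally, if $\alpha\in R_i^{k+1}$ we can take all $d_v=0$. ∎

For multiplicative $i'$ we have $W_{i+k}=\mathbb F_\ell$. We then scale the pairing so that an unramified $d_p$ contributes $d_p(\mathrm{Frob}_p)\operatorname{ord}_p\beta\in\mathbb F_\ell$.

## 3. Boxes and analytic estimates

We count $n\in\mathcal O_F$ with norm $Nn\le X$. Put
$$L=\log\log X,\qquad Y=\exp\exp\sqrt L,\qquad H=7L^{2/3}.$$
A quantity is *negligible* if it is $O_C(\exp(-L^C))$ for every $C$. The level $k$ stays bounded as $X\to\infty$, and constants may depend on its bound. Write $e(x)=\exp(2\pi\sqrt{-1}\,x/\ell)$.

Fix a generator of each prime of $F$. Divide $(Y,\infty)$ into intervals $(P,(1+L^{-2})P]$. A *box* is a set
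$$B=\{n_0p_1\cdots p_r:\ p_j\in X_j\}.$$
Here $n_0$ has only prime factors of norm at most $Y$. The set $X_j$ consists of the primes with norm in one interval, with left endpoint $P_j$, and $P_1<\dots<P_r$. When $F=\mathbb Q$ we keep in $X_j$ only the primes of one splitting type in $K$, and call $j$ *split* or *inert* accordingly. In Case III every $j$ is called split. The prime number theorem gives $|X_j|\gg P_j/(\log X)^2$ for $P_j\le X$.

A box is *good* if:

- **(B1)** all its elements have norm at most $X$;
- **(B2)** $\log Nn_0\le Le^{\sqrt L}$, and $n_0$ has at most $L^{2/3}$ distinct prime factors;
- **(B3)** $r=L+O(L^{2/3})$, and if $F=\mathbb Q$ there are $L/2+O(L^{2/3})$ split indices, with fixed implied constants;
- **(B4)** $\log P_h\ge e^{L^{2/3}}\log P_j$ whenever $h\ge j+H$.

**Lemma 2.** The good boxes are disjoint and contain all but $o(X)$ of the $n$ with $Nn\le X$.

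*Proof.* Only $O(XL/\log Y)$ of the $n$ have two prime factors, equal or not, in one interval. Every other $n$ lies in exactly one box.

Markov's inequality gives (B2) for almost all $n$, since the two averages are $O(\log Y)$ and $O(\sqrt L)$. The Turán–Kubilius inequality gives (B3). Then (B1) holds unless $Nn>(1-O(1/L))X$.

For (B4), divide the range of $\log\log Np$ into $O(L^{1/3})$ windows of length $2L^{2/3}$. By Turán–Kubilius, a given window contains more than $3L^{2/3}$ prime factors with probability $O(L^{-2/3})$. If no window does, primes whose indices differ by at least $H$ are separated by a whole window. ∎

From now on $B$ is a good box with the uniform probability measure. All estimates are uniform in $B$.

**Box norms.** Let $f$ be a function on $\prod_{j\in I}X_j$ with $|f|\le1$. A *cube* is a choice of $p_j^0,p_j^1\in X_j$ for each $j\in I$. Its vertices are the tuples $p^\nu$, $\nu\in\{0,1\}^I$. Define
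$$\|f\|^{2^{|I|}}=\mathbb E_{\text{cubes}}\prod_\nu\mathcal C^{|\nu|}f(p^\nu),$$
where $\mathcal C$ is complex conjugation. A *cylinder product* $u$ is a product of functions of modulus at most $1$, each independent of at least one variable. For such $u$,
$$|\mathbb E\,fu|\le\|f\|,\qquad \|fu\|^{2^{|I|}}\le\|f\|.\tag{4}$$
The first inequality is Cauchy–Schwarz applied once in each variable. The second follows from the first by fixing all the $p_j^1$ in the definition of $\|fu\|$.

**Lemma 3.** Let $M\supset K$ be Galois over $F$, of bounded degree, with $\mathrm{Gal}(M/K)$ an $\ell$-group. Suppose $\log P_j\ge e^{\sqrt L}\log|\mathrm{disc}\,M|$.

(a) If $j$ is split, the proportion of $p\in X_j$ that split completely in $M$ is at most $1/[M:K]+o(1)$.

(b) Let $\phi$ be a class function on $\mathrm{Gal}(M/F)$ with $|\phi|\le1$, orthogonal to all one-dimensional characters. Then $\mathbb E_{p\in X_j}\phi(\mathrm{Frob}_p)$ is negligible.

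*Proof.* The classical zero-free region of $\zeta_M$ contains at most one zero, which is real and simple. The resulting prime number theorem [IK, Theorems 5.13 and 5.33] has, on our interval, relative error
$$\ll(\log X)^{O(1)}\exp\Big(-\frac{c\log P_j}{\sqrt{\log P_j}+\log|\mathrm{disc}\,M|}\Big),$$
apart from the term of the exceptional zero. This error is negligible. For (a), count primes of $M$; the exceptional term is negative.

For (b), impose the splitting type by multiplying $\phi$ by $(1\pm\varepsilon)/2$, which preserves the hypothesis. It then suffices to treat irreducible characters of degree at least two. The group is supersolvable, hence monomial, so all its irreducible Artin $L$-functions are Hecke $L$-functions. A zero of one attached to a character of degree at least two is therefore a multiple zero of $\zeta_M$. So there is no main term and no exceptional term. ∎

For split $j$ and $p\in X_j$, choose a prime of $K$ above $p$, and write $(\cdot/p)$ for its $\ell$-th power residue symbol.

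**Lemma 4.** Suppose $j$ is split, $|j-h|\ge H$, $\ell\nmid c$ and $|u|,|u'|\le1$. Then $\mathbb E\,u(p_h)u'(p_j)(p_h/p_j)^c$ is negligible.

*Proof.* Let $P<P'$ be the two endpoints. For each value $q$ of the smaller prime, the symbol is a character $\xi_q$ of the larger one, with modulus of norm $P^{O(1)}$. It is a character on elements of $\mathcal O_F$ or, by Artin reciprocity, on ideals of $K$. For $q\ne q'$ the character $\xi_q\bar\xi_{q'}$ is non-principal. By periodicity, its sum over all elements or ideals of norm at most $2P'$ is $O(P'^{3/4})$.

Apply Cauchy–Schwarz in the larger variable and extend its range to all these elements or ideals. The square of the average is $\ll(\log X)^4/Y+(\log X)^2P'^{-1/4}$. ∎

## 4. The first descent

The *weight* of a vector in $\mathbb F_\ell^r$ is its number of non-zero entries. For $\alpha\in F^\times/F^{\times\ell}$ put $\alpha_j=\operatorname{ord}_{p_j}\alpha$. The weight of $\alpha$ is that of $(\alpha_j)$.

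**Lemma 5.** With probability $1-o(1)$, an element $n\in B$ has the following properties.

(a) Suppose $\gamma\in F^\times/F^{\times\ell}$ is supported on $\ell n$, has weight at most $L/100$, and is an $\ell$-th power at every split $p_j$ with $\gamma_j=0$. Then $\gamma\in K^{\times\ell}$.

(b) Let $F=\mathbb Q$. Suppose $\theta:G_{\mathbb Q}\to\mathbb Z/\ell$ is unramified outside $\ell n\infty$ and at all inert $p_j$, and is trivial at each $p_j$ where it is unramified. Then $\theta$ is trivial.

*Proof.* Write $\gamma=\gamma_*\prod p_h^{v_h}$ and $\theta=\theta_*\prod_{h\text{ split}}(\cdot/p_h)^{v_h}$, where $\gamma_*,\theta_*$ are supported on $\ell n_0\infty$. By (B2) there are $e^{o(L)}$ choices of $\gamma_*$ and $\theta_*$. We use a union bound.

Suppose $v=0$. If $\gamma_*$ or $\theta_*$ is non-trivial over $K$, apply Lemma 3(a) at the split $j>H+1$. It bounds the probability by $(1/\ell+o(1))^{L/3}$. The only other non-trivial $\theta_*$ is $\varepsilon$, in Case II, and it is non-trivial at inert primes.

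Suppose $v_h\ne0$ for some $h$. Consider the indices $j$ with $v_j=0$ and $|j-h|\ge H$, taking only split $j$ in (a). The symbols $(\gamma/p_j)$, or the values $\theta(p_j)$, are jointly uniform up to a negligible error. Indeed, in a non-trivial Fourier coefficient, choose an index $j$ that occurs and fix all primes except $p_h,p_j$. Exactly one residue symbol involves both, so Lemma 4 applies.

In (a) there are at most $e^{L/10}$ vectors $v$, and each has probability $O(\ell^{-L/3})$. In (b) a vector of weight $w$ has probability $O(\ell^{w-r+2H})$. The total in (b) is at most
$$e^{o(L)}\,\ell^{-L}\,(1+\ell(\ell-1))^{L/2}=o(1).\qquad∎$$

Call $n\in B$ *generic* if:

- **(G1)** for multiplicative $i$, each non-trivial element of $R_i^1$ has weight greater than $L/100$;
- **(G2)** in Case I, $R_0^1=0$;
- **(G3)** in Case II, $\alpha\beta$ has weight greater than $L/100$ for all $\alpha\in R_0^1\setminus\langle\delta_0\rangle$ and $\beta\in R_1^1$.

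**Lemma 6.** An element of $B$ is generic with probability $1-o(1)$.

*Proof.* Assume the conclusions of Lemma 5. By (2) and (a), an element violating (G1) can only be $-1$, in Case II. This contradicts (2) at an inert prime. Property (G2) follows from (2) and (b).

Suppose $\alpha,\beta$ violate (G3). Wherever $\alpha_j=\beta_j$, (2) shows that $\alpha\beta$ equals $(\delta_0\delta_1)^{\alpha_j}=(-1)^{\alpha_j}$ locally at $p_j$. By (a), $\alpha\beta=\pm1$. So $\alpha_j=\beta_j$ for all $j$, and $\alpha_j$ is constant on the inert indices. Then $\alpha$ or $\alpha\delta_0$ contradicts (b). ∎

## 5. Cocycles on a free group

Let $\mathcal P$ be the set of primes $p\nmid\ell$ dividing some element of $B$. Let $\Omega$ be the maximal pro-$\ell$ extension of $K$ unramified outside $\ell$ and $\mathcal P$, and let $G=\mathrm{Gal}(\Omega/F)$. Every $\rho_n$ with $n\in B$ factors through $G$. So does every cocycle with values in a finite $\ell$-primary $G$-module that is unramified outside $\ell,\mathcal P,\infty$.

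For $p\in\mathcal P$ choose a decomposition group $G_p\subset G$, a Frobenius element $\bar\sigma_p$, and an inertia generator $\bar\tau_p$ with $\chi_p(\bar\tau_p)=\zeta$. Since $\Omega$ contains $\mu_{\ell^\infty}$, unramified local cocycles in such modules factor through $G_p$.

The maximal elementary abelian $\ell$-extension of $K$ unramified outside $\ell$ is $K_1=K(\zeta^{1/\ell},\lambda^{1/\ell})$. In Case III choose $\bar x_1,\bar x_2\in G$ giving a basis of $\mathrm{Gal}(K_1/K)$. If $F=\mathbb Q$, let $\bar x_1$ be a complex conjugation. It does not act as a scalar on $\mathrm{Gal}(K_1/K)$, so we can choose $\bar x_2$ such that $\bar x_2$ and $\bar x_1\bar x_2\bar x_1$ give a basis. By the Frattini argument applied to $\mathrm{Gal}(\Omega/K)$, the elements $\bar x_1,\bar x_2,\bar\tau_p$ generate $G$.

Let $\Gamma$ be the free profinite group on symbols $x_1,x_2,\tau_p$, and let $\pi:\Gamma\to G$ be the resulting surjection. Choose lifts $\sigma_p\in\Gamma$ of $\bar\sigma_p$, and put $\Gamma_p=\langle\sigma_p,\tau_p\rangle$. At the place above $\ell$, let $\Gamma_v$ be generated by lifts of a bounded number of generators of a decomposition group $G_v$. If $F=\mathbb Q$, put $\Gamma_\infty=\langle x_1\rangle$. A cocycle on $\Gamma$ can be given arbitrary values on the free generators.

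**Lemma 7.** Let $U$ be a finite $G$-module whose composition factors are $\mu_\ell$ or $\mathbb Z/\ell$. Let $z\in Z^1(\Gamma,U)$. If each $z|_{\Gamma_v}$ factors through $G_v$, then $z$ factors through $G$.

*Proof.* For $U=\mu_\ell$, both $Z^1(G,U)$ and $Z^1(\Gamma,U)$ have dimension $|\mathcal P|+2$. The first is spanned by the Kummer cocycles of $\mathcal P$ and two others. These are $3$ and a coboundary in Case I, $-1$ and $2$ in Case II, and $\zeta$ and $\lambda$ in Case III.

For $U=\mathbb Z/3$ in Case I, the hypothesis forces $z$ to kill $x_1$ and the $\tau_p$ with $p$ inert. The cubic characters of conductor $9$, and of conductor $p$ for split $p\in\mathcal P$, span the remaining possibilities.

In general, take a simple submodule $W\subset U$. By induction $z\bmod W$ factors through $G$. It lifts to $U$ everywhere locally, so by (F1) it has a global lift $z'$. By (F2) we may take $z'$ to factor through $G$. Apply the simple case to $z-z'$. ∎

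**Dependence on the primes.** Choose roots so that $\chi_n=\chi_{n_0}\prod\chi_{p_j}$ on $B$. Introduce commuting variables $y_p$ with $y_p^2=y_p$, for $p\in\bigcup X_j$. Put $y_J=\prod_{p\in J}y_p$ and
$$\mathbb T_i=\bigoplus_J T_{i+|J|}\,y_J.$$
Let $g\in G$ act by $\prod_p\big(1+(\chi_p(g)-1)y_p\big)\rho_{n_0}(g)$. This preserves $\mathbb T_i$ because $\lambda\mid\chi_p(g)-1$. It is an action because it is one at every specialization $y_p\in\{0,1\}$. Setting $y_p=1$ exactly for $p\mid n$ gives $\rho_n$.

For a free generator $\gamma$ and $w\in T_i$, take the $\mathbb T_i$-valued cocycle with value $w$ at $\gamma$ and $0$ at the other generators. Let $D_{\gamma,J}(g)w$ be the coefficient of $y_J$ in its value at $g$. By specializing, every cocycle $z$ on $\Gamma$ for $\rho_n$, with values in $T_i$ or a quotient, satisfies
$$z(g)=\sum_\gamma\ \sum_{J\subset\{p_1,\dots,p_r\}}D_{\gamma,J}(g)\,z(\gamma),\qquad D_{\gamma,J}(g)T_i\subset T_{i+|J|}.\tag{5}$$
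The operator $D_{\gamma,J}(g)$ depends on $\gamma,J,g$, but not otherwise on $n\in B$.

For multiplicative $i$, the map $\lambda^{i+|J|}y_J\mapsto t_J$ identifies $\mathbb T_i/\mathbb T_{i+1}$ with $\mathbb A=\mathbb F_\ell[t_p]/(t_p^2)$. The action on $\mathbb A$ is
$$(gf)(t)=\varepsilon(g)\prod_p(1+\psi_p(g)t_p)\cdot f(\varepsilon(g)t),$$
where $\psi_p$ is the Kummer cocycle defined by $\chi_p\equiv1+\psi_p\lambda\pmod{\lambda^2}$.

Let $Z_p:\Gamma\to\mathbb A$ be the cocycle with value $1$ at $\tau_p$ and $0$ at the other generators. Let $c_{p,J}(g)$ be the coefficient of $t_J$ in $Z_p(g)$. Then $D_{\tau_p,J}(g)$ induces multiplication by $c_{p,J}(g)$ from $W_i$ to $W_{i+|J|}$.

For a set of indices $S$ and distinct indices $a,b\notin S$, define the *Milnor number*
$$[a,S,b]=c_{p_a,\{p_s:\,s\in S\}}(\sigma_{p_b})\in\mathbb F_\ell.$$
It is a function of the primes with indices in $S\cup\{a,b\}$.

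**Profiles.** Call the places dividing $\ell n_0\infty$ *fixed*. The *test elements* for $n$ are the chosen generators of $\Gamma_v$ at fixed places, and $\sigma_{p_1},\dots,\sigma_{p_r}$. For $k\ge1$, the *$k$-profile* of $n$ records the following, for $i=0,1$ and each test element $g$:

1. the values $\chi_{p_j}(g)$, and the action of $\rho_{n_0}(g)$ on $T_{i-1}/T_{i+k+1}$;
2. the maps $D_{\gamma,J}(g):T_i\to T_i/T_{i+k+1}$, for $\gamma\in\{x_1,x_2\}\cup\{\tau_p:p\mid n\}$ and $J\subset\{p_1,\dots,p_r\}$, whenever $\gamma,J,g$ together involve at most $k+1$ of the $p_j$.

Entries are labelled by the indices $j$, not by the primes. A *$k$-atom* is the set of $n\in B$ with a given $k$-profile. There are at most $\exp(L^{O(1)})$ atoms, and $k$-atoms refine $(k-1)$-atoms. Each entry depends on at most $k+1$ primes. So the indicator of a $k$-atom is a cylinder product in any $k+2$ of the variables.

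Given $n,n'\in B$, we *transport* a cocycle by copying its values on the free generators. The value at $\tau_{p_j}$ is assigned to $\tau_{p'_j}$, and the value $0$ to $\tau_p$ for $p\nmid n'$.

**Proposition 8.** On a $k$-atom $\Phi$, transport identifies the groups $R_i^1\supset\dots\supset R_i^k$ for the different $n$. It preserves the exponents $\alpha_j$ and the restrictions to fixed places.

If $i,i'$ are multiplicative, $i+i'+k=-1$, $\alpha\in R_i^k$ and $\beta\in R_{i'}^k$, then on $\Phi$
$$\langle\alpha,\beta\rangle_k=\text{constant}+\sum_{a,b,\ |S|=k}\alpha_a\beta_b\,[a,S,b].\tag{6}$$

*Proof.* By periodicity assume $i\in\{0,1\}$. Let $n,n'\in\Phi$. Take a lift $(z,z_v)$ of $\alpha$ at $n$, with $d_p$ unramified for $p\nmid\ell$. Then $z$ factors through $G$ and kills $\tau_p$ for $p\nmid n$. Let $z'$ be its transport, a cocycle on $\Gamma$ for $\rho_{n'}$ with values in $T_i/T_{i+k+1}$. Only terms with $|J|\le k$ contribute to (5).

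At a fixed place $v$ we have $\rho_n=\rho_{n'}$. Each term of (5) at a test element there involves at most $k+1$ primes. Hence $z'=z$ on $\Gamma_v$, and we keep the same $z_v$.

At $p_b$, write $z_{p_b}$ in the form (1). Define $z'_{p'_b}$ by (1) using $\rho_{n'}$ and the same $w$. By item 1 of the profile, the values of these two cocycles at the chosen Frobenius elements agree modulo $T_{i+k+1}$. In particular $z'_{p'_b}\in\mathcal Z_{p'_b}(i)$.

The difference $d'=z'-z'_{p'_b}$ vanishes at $\tau_{p'_b}$. Moreover $d'(\sigma_{p'_b})-d_{p_b}(\sigma_{p_b})$ comes only from the terms of (5) involving $k+2$ primes. Those terms have $|J|=k$, so they lie in $W_{i+k}$. For multiplicative $i$ their sum is $\sum_{a,S}\alpha_a[a,S,b]$. Thus $d'$ is an unramified cocycle with values in $W_{i+k}$.

At the remaining primes $z'$ is unramified. By Lemma 7 it is a Galois cocycle, and we have shown that it is Selmer modulo $T_{i+k}$. Transport is linear and invertible, and it preserves coboundaries in $W_i$. This proves the first assertions at level $k$, and likewise at lower levels.

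In the pairing, the fixed places contribute a constant, $p_b$ contributes $\beta_b\,d_{p_b}(\sigma_{p_b})$, and the other primes contribute zero. This gives (6). ∎

It follows that genericity is constant on atoms. On a generic atom transport preserves $\delta_i$, since this is the only element of $R_i^1$ with all exponents $1$.

## 6. Two properties of Milnor numbers

Let $|S|=k\ge1$ and $I=S\cup\{a,b\}$. Consider a cube with $p_j^0\ne p_j^1$ for all $j\in I$. Write $\Delta$ for the alternating sum over its vertices.

Let $A=\mathbb F_\ell[t_s:s\in S]/(t_s^2)$ be the quotient of $\mathbb A$ given by $t_{p_s^0}\mapsto t_s$, $t_{p_s^1}\mapsto-t_s$, and $t_p\mapsto0$ otherwise. Let $Z_a$ be the image of $Z_{p_a^0}-Z_{p_a^1}$ in $A$, and define $Z_b$ in the same way.

For $J\subset S$, the coefficient of $t_J$ in $Z_a(g)$ is the alternating sum of $c_{p_a,\{p_s:\,s\in J\}}(g)$ in the coordinates $J\cup\{a\}$. So, writing $\operatorname{top}$ for the coefficient of $t_S$,
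$$\Delta[a,S,b]=\operatorname{top}Z_a(\sigma_{p_b^0})-\operatorname{top}Z_a(\sigma_{p_b^1}).\tag{7}$$

Call $(a,S,b)$ *separated* if $b\ge H+\max(S\cup\{a\})$.

**Proposition 9.** Fix $k_0$. The choices in §5 can be made so that $\|e(\kappa[a,S,b])\|$ is negligible for all $\kappa\in\mathbb F_\ell^\times$ and all separated triples with $1\le|S|\le k_0$.

*Proof.* Start from any choices. Independently for each $p$, conjugate $(\bar\sigma_p,\bar\tau_p)$ by a Haar-random element of $G$, inverting $\bar\tau_p$ if necessary to keep its normalization. This determines $\pi$. Then choose the $\sigma_p\in\pi^{-1}(\bar\sigma_p)$ independently and uniformly.

There are only $L^{O(1)}$ triples. It therefore suffices to show, for each, that the following quantity has negligible expectation over these choices:
$$\|e(\kappa[a,S,b])\|^{2^{k+2}}=\mathbb E_{p_j^0,p_j^1\ (j\ne b)}\Big|\mathbb E_{q\in X_b}\,\phi_0(\sigma_q)\Big|^2,\qquad \phi_0=e(\kappa\operatorname{top}Z_a).$$
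Tuples with some $p_j^0=p_j^1$ have negligible probability, and we discard them.

Fix any other tuple, and let $\mathcal P'$ be its set of $2k+2$ primes. Kill the $\tau_p$ with $p\notin\mathcal P'$, in $\Gamma$ and in $G$. This gives a surjection $\pi':\Gamma'\to G'$, and $\ker\pi$ maps onto $\ker\pi'$. The map $\pi'$ depends only on the conjugations made at $\mathcal P'$. Condition on those. The images in $\Gamma'$ of the $\sigma_q$, $q\in X_b$, are then independent. Each is a uniform lift of a uniform element of the Frobenius class of $q$ in $G'$.

The function $\phi_0$ does not depend on the random choices, because the values of $\varepsilon$ and $\psi_p$ on the free generators do not. It factors through the image of $\Gamma'$ in $A\rtimes\mathrm{Aut}(A)$, which has bounded order. Average $\phi_0$ over the fibres of $\pi'$ and over conjugacy classes, obtaining a class function $\phi$ on $G'$. By independence, the conditional expectation of the square above is at most
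$$\big|\mathbb E_{q\in X_b}\phi(\mathrm{Frob}_q)\big|^2+|X_b|^{-1}.$$
Here $\phi$ factors through $\mathrm{Gal}(M/F)$ for a field $M\supset K$ of bounded degree, unramified outside $\ell,\mathcal P',\infty$. Thus $\log|\mathrm{disc}\,M|\ll\max_{j\in S\cup\{a\}}\log P_j$. By (B4), the size hypothesis of Lemma 3 holds at $b$.

It remains to show that $\phi$ is orthogonal to each one-dimensional character $\theta$. If $h$ acts trivially on $A$, then so does the commutator $[g,h]$, and $Z_a([g,h])=(g-1)Z_a(h)$. Now $\tau_{p_a^0}$ acts trivially and $\tau_{p_s^0}$ acts as $1+t_s$. Hence, for $S=\{s_1,\dots,s_k\}$, the commutator
$$\xi=[\tau_{p_{s_1}^0},[\tau_{p_{s_2}^0},\dots,[\tau_{p_{s_k}^0},\tau_{p_a^0}]\dots]]$$
acts trivially on $A$ and has $Z_a(\xi)=t_S$. So $\phi_0(\xi g)=e(\kappa)\phi_0(g)$, while $\theta(\pi'\xi)=1$. By translation invariance,
$$\int_{G'}\phi\,\bar\theta=\int_{\Gamma'}\phi_0\cdot(\bar\theta\circ\pi')=0.$$
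Lemma 3(b) finishes the proof. ∎

Fix such choices from now on. The next lemma is a form of higher Rédei reciprocity; compare [KP].

**Lemma 10.** In Case I assume $k$ is odd. Fix the primes outside $I$. If all vertices of a cube lie in one $k$-atom, then
$$\Delta[b,S,a]=(-1)^k\,\Delta[a,S,b].$$

*Proof.* Both sides vanish if some $p_j^0=p_j^1$, so assume not. Alternating sums of profile entries vanish. This gives the following local description of $Z_a$.

- At a fixed place, $Z_a$ is zero on $\Gamma_v$.
- At $p=p_s^0$ or $p_s^1$, we have $Z_a(\tau_p)=0$. The coefficients of $t_J$ in $Z_a(\sigma_p)$ with $s\notin J$ involve at most $k+1$ indices, so they vanish. Hence $Z_a(\sigma_p)$ lies in $t_sA$, the inertia invariants, and $Z_a$ is an unramified local cocycle.
- At $p\in\{p_a^0,p_a^1,p_b^0,p_b^1\}$, we have $\psi_{p_s^0}=\psi_{p_s^1}$ on $G_p$. So $G_p$ acts on $t_J$ by $\varepsilon^{|J|+1}$. At $p_a^0$ and $p_a^1$, the cocycle $Z_a$ is $\psi_p$ and $-\psi_p$ respectively, plus an unramified cocycle.
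- At every other prime, including $p_b^0$ and $p_b^1$, $Z_a$ is unramified.

By Lemma 7, $Z_a$ is a Galois cocycle. The same holds for $Z_b$.

The form $(f,f')\mapsto\operatorname{top}\big(f(t)f'(-t)\big)$ is an equivariant pairing $A\times A\to\mathbb F_\ell(\varepsilon^k)=\mu_\ell$, because $(1+ct_s)(1-ct_s)=1$. So the local invariants of $Z_a\cup Z_b$ sum to zero. Unramified cocycles are orthogonal, so only the four primes with index $a$ or $b$ contribute.

By (7), those with index $b$ contribute $\Delta[a,S,b]$. Those with index $a$ contribute $-(-1)^k\Delta[b,S,a]$. The first sign comes from anticommutativity of the cup product, and the second from $t\mapsto-t$. ∎

## 7. Proof of Theorem A

For generic $n$, call $(\alpha,\beta)$ a *useful pair at level $k$* in any of these situations:

- (i) $k$ is odd, $i$ is multiplicative, and $\alpha,\beta\in R_i^k$ are linearly independent in $\bar R_i^k$;
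- (ii) we are in Case II, $k$ is even, and $\alpha\in R_0^k$, $\beta\in R_1^k$ are non-zero in $\bar R_0^k$, $\bar R_1^k$;
- (iii) we are in Case III, $k$ is even, and $\alpha=\beta\in R_1^k$ is non-zero in $\bar R_1^k$.

In each situation $\beta\in R_{i'}^k$ by periodicity, so $\langle\alpha,\beta\rangle_k$ is defined.

**Proposition 11.** Let $\Phi$ be a generic $k$-atom with $k\le k_0$, and let $(\alpha,\beta)$ be a useful pair on it. For $c\in\mathbb F_\ell^\times$, the average $\mathbb E_{n\in B}\,1_\Phi\,e(c\langle\alpha,\beta\rangle_k)$ is negligible.

*Proof.* By Lemma 1 we may subtract multiples of the classes $\delta_i$ from $\alpha$ and $\beta$. This translates all the points $(\alpha_j,\beta_j)\in\mathbb F_\ell^2$ by a common vector. We first find a separated triple for which, after such a translation,
$$\alpha_s=\beta_s=0\quad(s\in S),\qquad \kappa:=\alpha_a\beta_b+(-1)^k\alpha_b\beta_a\ne0.$$
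Call a point *popular* if it equals $(\alpha_j,\beta_j)$ for at least $L/1000$ indices. The other points account for fewer than $L/100$ indices in all.

In situations (i) and (ii), genericity says that each affine line misses more than $L/100$ of the $(\alpha_j,\beta_j)$. So there are three non-collinear popular points. Let $b$ be the largest index giving any of them. Let $a$ be the smallest index giving a second of them, and let $S$ consist of the $k$ smallest indices giving the third. These are smaller than $b$ by at least $L/1000-k\ge H$. Translate the third point to the origin. Since $k$ is odd or $\ell=2$, $\kappa$ is a non-zero determinant.

In situation (iii), (G1) gives two popular points. Let $b$ be the largest index giving either, and let $a$ be the smallest index giving the same point as $b$. Let $S$ consist of the $k$ smallest indices giving the other point, which we translate to the origin. Then $\kappa=2\alpha_b^2\ne0$ in $\mathbb F_3$.

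Now fix the primes outside $I=S\cup\{a,b\}$. Every non-zero term of (6) omits a variable in $I$, except those in
$$f=\alpha_a\beta_b[a,S,b]+\alpha_b\beta_a[b,S,a].$$
By (4), the average over the variables in $I$ has modulus at most $\|1_\Phi e(cf)\|$. Only cubes contained in $\Phi$ contribute to this norm. So Lemma 10, followed by the second inequality of (4), gives
$$\|1_\Phi e(cf)\|=\|1_\Phi e(c\kappa[a,S,b])\|\le\|e(c\kappa[a,S,b])\|^{2^{-k-2}}.$$
This is negligible by Proposition 9. ∎

The error stays negligible when summed over all atoms and all pairs, since there are only $\exp(L^{O(1)})$ of them.

For generic $n$ put $r_k=\dim\bar R_1^k$ in Cases I and III, and $r_k=\dim\bar R_0^k+\dim\bar R_1^k$ in Case II. For other $n$ put $r_k=0$.

**Step 1: $r_2$ is bounded on average.** Let $i$ be multiplicative. By Lemma 1, $\bar R_i^2$ lies in the left kernel of the pairing on $\bar R_i^1$. Therefore
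$$|\bar R_i^2|\le|\bar R_i^1|^{-1}\sum_{\alpha,\beta\in\bar R_i^1}e(\langle\alpha,\beta\rangle_1).$$
At most $(\ell+1)|\bar R_i^1|$ pairs are linearly dependent, and all others are useful. Summing Proposition 11 over the generic $1$-atoms gives
$$\mathbb E\,1_{\rm generic}\,|\bar R_i^2|\le\ell+1+o(1).$$
Hence $\mathbb E\,r_2\le8$ for large $X$.

**Step 2: useful pairs lower the dimension.** Let $U_k$ be the set of generic $n$ having a useful pair at level $k$. It is a union of $k$-atoms. Choose one useful pair on each. By Proposition 11, the set of $n\in U_k$ where the chosen pairing is non-zero has probability $(1-1/\ell)\Pr(U_k)+o(1)$. For those $n$, Lemma 1 gives $r_{k+1}<r_k$. Thus
$$\mathbb E(r_k-r_{k+1})\ge\tfrac12\Pr(U_k)-o(1).$$
Summing and using Step 1,
$$\sum_{k=2}^{k_0}\Pr(U_k)\le16+o(1).\tag{8}$$

**Step 3: conclusion.** Suppose a generic $n$ violates the bound of Theorem A. We apply (3).

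- In Case I, (G2) gives $\dim\bar R_1^\infty\ge2$. So there is a pair of type (i) at every odd level.
- In Case II, either some $\bar R_i^\infty$ has dimension at least two, or both are non-zero. This gives a pair of type (i) at every odd level, or of type (ii) at every even level.
- In Case III, $\bar R_1^\infty\ne0$. This gives a pair of type (iii) at every even level.

Take $k_0=2h+1$. Each such $n$ then lies in at least $h$ of the sets in (8). By Lemmas 2 and 6, the exceptions to Theorem A have upper density at most $16/h$. Since $h$ is arbitrary, they have density zero. ∎

## 8. Proofs of the corollaries

We use three known results.

*Parity* [DD, Theorem 1.4]. For every $E/\mathbb Q$ and every prime $\ell$, the root number equals $(-1)^{s_\ell(E/\mathbb Q)}$.

*Rank zero converse* [BT, Theorem 1.1]. Let $E$ have complex multiplication by an order of an imaginary quadratic field $K$, and be defined over $F=K$ or $\mathbb Q$. For any prime $\ell$, $s_\ell(E/F)=0$ implies $L(E/F,1)\ne0$.

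*Root numbers.* Each sign has density $1/2$ in both families. For $C_n$ this is [ABS, Theorem 1.4]. For $Q_n$ with $4\nmid n$, the formula of [BS] gives the root number as
$$-\operatorname{sgn}(n)\,\eta(n)\prod_{p\text{ odd},\ \operatorname{ord}_pn\equiv2\ (4)}\Big(\frac{-1}p\Big),$$
where $\eta(n)=-1$ for $n\equiv1,3,11,13\pmod{16}$ and $\eta(n)=1$ otherwise. For even $n$, replacing $n$ by $-n$ reverses it. For odd $n$, fix the sign and the powerful part; the squarefree cofactor is equidistributed among the odd classes modulo $16$. Multiples of $4$ reduce to these cases because $Q_{-4n}$ is isogenous to $Q_n$.

**Corollary B.** By Theorem A and parity, almost all curves of root number $+1$ have corank $0$, and almost all of root number $-1$ have corank $1$. Corank $0$ gives rank $0$ and, by the converse, $L(E,1)\ne0$. Root number $-1$ forces $L(E,1)=0$.

The group $C_n(\mathbb Q)$ is torsion-free unless $n$ is a cube or twice a cube. Outside this set of density zero, $n$ is a sum of two rational cubes exactly when $C_n$ has positive rank. Since $C_{-n}\cong C_n$, the densities are unchanged on restricting to $n>0$. ∎

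**Corollary C.** Apply the rank one converse to the curves of corank one. By the theorems of Gross–Zagier and Kolyvagin, analytic rank at most one implies that the rank equals the analytic rank and that the Tate–Shafarevich group is finite. ∎

**Corollary D.** Let $\tilde\chi_n$ be the Hecke character with $\tilde\chi_n((\nu))=(\nu/n)_3\,\bar\nu$ for $\nu\equiv1\pmod3$. The proof of [As, Theorem I.2] uses only the formula of his Lemma I.3 and the Chinese remainder theorem. It therefore applies to squarefree $n$, and gives
$$|L(1,\tilde\chi_n)|=\varpi_1|\mathscr G_n|/|n|,$$
where $\varpi_1$ is Asai's real period. By cubic reciprocity, $\tilde\chi_n$ is the conjugate of the Hecke character $(\nu)\mapsto\overline{(n/\nu)_3}\,\nu$ of $C_n$. Hence $L(C_n/\mathbb Q(\omega),1)=|L(1,\tilde\chi_n)|^2$.

By Theorem A(3) and the rank zero converse, this value is non-zero for almost all $n\in\mathbb Z[\omega]$. The squarefree $n\equiv1\pmod 3$ have positive density, so it is non-zero for almost all of them. ∎
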